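\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mbf}{\mathbf}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}

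\begin{document}
\title{Finite Langlands correspondence\\ with integral coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For reductive groups with connected center over a finite field $\mb{F}_q$, we
construct an integral categorical Langlands correspondence for the
representations that have a degenerate Whittaker model. It holds in all types
and for all primes $\ell\nmid q$. We deduce that this part of the unipotent
$\ell$-blocks depends only on the closed subgroup of $\mb{Z}_\ell^\times$
generated by $q$.
\end{abstract}

\section{Introduction}

In \cite{Ima}, Imai constructs the Langlands correspondence over finite fields
formulated in \cite{IV}. He obtains it from an equivalence of semisimple
$\ol{\mb{Q}}_\ell$-linear categories. Over an $\ell$-adic ring of integers the
category of representations contains much more, such as decomposition numbers
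and extensions. One would like to describe it too by the dual group and the
Weil group. Such a description has a test. The profinite completion of the
quotient $\mb{Z}_\ell\rtimes_q\mb{Z}$ of the Weil group of $\mb{F}_q$ depends only
on the closed subgroup of $\mb{Z}_\ell^\times$ generated by $q$, so one expects
the same of the unipotent $\ell$-blocks. For fusion systems this invariance is
a theorem of Broto, M{\o}ller and Oliver \cite{BMO}. See \cite{Rou} for the
circle of questions on genericity of blocks. This paper gives a description,
and proves the invariance, for the part of the category seen by degenerate
Whittaker models.

Let $\mbf{G}$ be a connected reductive group over a field $k$ with $q$ elements
and characteristic $p$, and put $G=\mbf{G}(k)$. We assume that the center of
$\mbf{G}$ is a torus. Let $\ell\neq p$ be any prime, and let $\cO$ be the ring of
integers of a sufficiently large finite extension $K$ of $\mb{Q}_\ell$. We fix an
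integer $m\geq1$ prime to $p\ell$, and consider the blocks whose inertial
parameters have order dividing $m\ell^n$ for some $n$. Every block is included
for some $m$, and $m=1$ gives the unipotent blocks. Let $\cS(G)$ be the
endomorphism algebra of the component in these blocks of the sum of all the
degenerate Gelfand--Graev modules, the non-degenerate one included. The
category of right $\cS(G)$-modules is the quotient of the category of modules
in these blocks by the modules without a degenerate Whittaker model. Every
simple module with generic cuspidal support survives in the quotient. Write
$\Lat(\cS(G))$ for the category of $\cS(G)$-modules that are free of finite rank
over $\cO$.

\begin{thm}[Theorem \ref{thm:equiv}]\label{thm:A}
There is an $\cO$-linear equivalence
\[
 \Lat(\cS(G))\cong \Sh_q(Y,\cZ).
\]
Here $Y$ is the quotient of a vector space by the relative Weyl group, and
$\cZ$ is a constructible sheaf of rings on $Y(\mb{C})$ whose stalks are the
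rings of functions on the inertial L-parameters of the Levi subgroups. The
right-hand side is the category of constructible $\cZ$-modules satisfying the
three local conditions of Definition \ref{defn:Sh}.
\end{thm}

The variety $Y$ is defined over $\mb{Q}$, so automorphisms of $\mb{C}$ act on its
constructible sheaves. This symmetry is invisible on the side of $G$, and it
changes $q$. We state the result here for split groups and unipotent blocks.

\begin{thm}[Theorem \ref{thm:change}]\label{thm:B}
Let $\mbf{G}$ and $\mbf{G}'$ be split groups over $\mb{F}_q$ and $\mb{F}_{q'}$ with
the same root datum, and let $m=1$. If $q$ and $q'$ generate the same closed
subgroup of $\mb{Z}_\ell^\times$, then $\cS(G)\cong\cS(G')$ as $\cO$-algebras.
In particular, the columns of the two decomposition matrices that belong to
simple modules with a degenerate Whittaker model agree.
\end{thm}

The prime $\ell$ may be bad, and the defect groups are arbitrary. The two
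fields may have different characteristics, and $q$ and $q'$ need not be
congruent modulo $\ell$. For example, the theorem applies to $E_8(4)$ and
$E_8(5)$ at $\ell=11$, and to $E_8(2)$ and $E_8(3)$ at $\ell=5$. In the next
case it covers a whole block.

\begin{cor}[Corollary \ref{cor:principal}]\label{cor:C}
Let $\mbf{G}$ be split, and let $\ell$ be an odd good prime dividing $q-1$. Up to
Morita equivalence, the principal block of $\cO G$ depends only on the root
datum and on the $\ell$-part of $q-1$.
\end{cor}

Thus the principal $7$-blocks of $E_8(8)$ and $E_8(29)$, whose defect groups
are not abelian, are Morita equivalent. Proposition \ref{prop:young} expresses
the unipotent decomposition numbers of these blocks through permutation
modules of the Weyl group.

We do not prove the invariance for all blocks. Simple modules without a
degenerate Whittaker model, such as the non-generic cuspidal ones, are outside
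the scope of our method.

For $\GL_n$ and for classical groups at linear primes, decomposition numbers
are governed by $q$-Schur algebras (\cite{DJ}, \cite{GH}). For independence of
$q$ for blocks of $\GL_n$ in characteristic $\ell$, see \cite{CR}. If $\ell$ does
not divide the order of the Weyl group, Corollary \ref{cor:C} follows from a
theorem of Puig \cite{Pui}. In general type, Eteve \cite{EteGen} interpolates
the unipotent categories in $q$ by means of categorical traces, and Donovan's
conjecture, proved in \cite{Don}, gives finitely many Morita classes for a
given defect. As far as we know, Theorems \ref{thm:A} and \ref{thm:B} do not
follow from these works.

Several ideas are borrowed. Kapranov and Schechtman \cite{KS} encode
Harish-Chandra functors by perverse sheaves on $Y$, and we use their cell
decomposition. Our intertwining operators are normalized by Whittaker models,
as in the work of Shahidi \cite{Sha}. The Galois action on profinite braid
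groups is classical (see \cite{Iha}). What we add is the sheaf $\cZ$ and a local
extension property that recovers the integral structure.

\section{Langlands parameters}

We choose a Borel pair $\mbf{T}\subset\mbf{B}$ over $k$. Let $\Phi$ be the set of
absolute roots, $W$ the absolute Weyl group and $X=X_*(\mbf{T})$. Our assumption
on the center says that $X^*(\mbf{T})/\mb{Z}\Phi$ is torsion free, and it passes
to Levi subgroups. The Frobenius acts on $X$ by $F=q\phi$, where $\phi$ is an
automorphism of finite order of the based root datum. The dual torus is
$\wh{T}=\Spec\cO[X]$.

We regard $V=X^\phi\otimes\mb{Q}$ as an affine space over $\mb{Q}$. The relative
Weyl group $W^\phi$ acts on it as a reflection group, and we put $Y=V/W^\phi$.
For $v\in V(\mb{C})$, let $\Phi_v$ be the set of roots vanishing at $v$, let
$W_v$ be its Weyl group, and let $\mbf{L}_v\supset\mbf{T}$ be the corresponding
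Levi subgroup. The stabilizer of $v$ in $W^\phi$ is $W_v^\phi$. A \emph{stratum}
is a subset of $V(\mb{C})$ defined by fixing $\Phi_v$. A stratum $S$ is the
complement of finitely many hyperplanes in a linear subspace $\ol{S}$, and we
call them the walls of $S$.

Sheaves on $Y(\mb{C})$ are the same as $W^\phi$-equivariant sheaves $\cF$ on
$V(\mb{C})$ such that $W_v^\phi$ acts trivially on the stalk $\cF_v$ for every
$v$. We call $\cF$ constructible if it is locally constant on the strata, with
finitely generated stalks. A subscript $K$ denotes extension of scalars.

\begin{defn}
Let $\Sigma_v$ be the set of $F$-stable $W_v$-orbits in
$\wh{T}(\ol{\mb{Q}}_\ell)$ whose elements have order dividing $m\ell^n$ for some
$n$. Let $Z_v$ be the image of the evaluation map
$\cO[X]^{W_v}\to K^{\Sigma_v}$. For $s\in\Sigma_v$, we write $1_s\in Z_{v,K}$ for
its characteristic function.
\end{defn}

After a choice of a generator of the inertia group, the finite set $\Sigma_v$
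consists of the classes of inertial L-parameters of $\mbf{L}_v$, in the sense of
\cite{IV}, of the stated order. If $\Phi_{v'}\subset\Phi_v$, the natural map
$\Sigma_{v'}\to\Sigma_v$ induces $Z_v\to Z_{v'}$. With these maps the $Z_v$ form
an equivariant sheaf of rings on $V(\mb{C})$, constant on each stratum. It
descends to a sheaf $\cZ$ on $Y(\mb{C})$.

We call $(v,s)$ \emph{cuspidal} if $s\in\Sigma_v$ does not come from any
$\Sigma_{v'}$ with $\Phi_{v'}\subsetneq\Phi_v$. Let $Y^\circ$ be the quotient by
$W^\phi$ of the space of cuspidal pairs, and let $j\colon Y^\circ\to Y$ be the
projection. Each component of $Y^\circ$ has the form $S/W(S,s)$. Here $S$ is a
stratum, and $W(S,s)$ is the group of automorphisms of $S$ induced by the
stabilizer of $(S,s)$ in $W^\phi$. This group acts freely on $S$.

A constructible $\cZ$-module $\cF$ gives a local system $\cF^\circ$ on $Y^\circ$
with stalk $1_s\cF_{v,K}$ at $(v,s)$. Conversely, if $\mc{L}$ is a $K$-local
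system on $Y^\circ$, evaluation at $s$ makes $j_*\mc{L}$ a $\cZ$-module, and
\begin{equation}\label{eq:adj}
 \Hom_{\cZ}(\cF,j_*\mc{L})=\Hom(\cF^\circ,\mc{L}).
\end{equation}
For a wall $H$ of $S$, let $T_H$ be the transport along a small positive loop
in $S/W(S,s)$ around the image of $H$ in $\ol{S}/W(S,s)$. We choose a general
point $h\in H$ and a representative of $s$, and put
\[
 n(H,s)=\tfrac12\,\#\{\alpha\in\Phi_h\mid s(\alpha^\vee)=1\}.
\]

\begin{defn}\label{defn:Sh}
Let $\Sh_q(Y,\cZ)$ be the category of constructible $\cZ$-modules $\cF$ with
$\cO$-free stalks that satisfy the following conditions.
\begin{enumerate}
\item[(1)] The natural map $\cF_K\to j_*\cF^\circ$ is an isomorphism.
\item[(2)] For each component $S/W(S,s)$ and each wall $H$ of $S$, we have
\[
 (T_H-1)(T_H+q^{n(H,s)})=0
\]
on $\cF^\circ$ if $W(S,s)$ contains the reflection in $H$, and $T_H=1$ otherwise.
\item[(3)] For each $v$, the map
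$\mc{H}om_{\cZ}(\cF,\cZ)_v\to\Hom_{Z_v}(\cF_v,Z_v)$ is surjective, where the
internal Hom is taken on $Y(\mb{C})$.
\end{enumerate}
\end{defn}

The stratification is locally a product along each stratum, and each stratum
has real points. So it suffices to test (1) and (3) at points of $V(\mb{R})$.

\section{Gelfand--Graev modules}

We fix an isomorphism $\ol{k}^\times\cong\mb{Z}_{(p)}/\mb{Z}$. It identifies the
geometric conjugacy classes of \cite[\S5]{DL} with the set $\Sigma$ of all
$F$-stable $W$-orbits in $\wh{T}(\ol{\mb{Q}}_\ell)$. For $s\in\Sigma$, let
$\varepsilon_s\in KG$ be the central idempotent of the corresponding series.

The Gelfand--Graev module $\widetilde\Gamma$ is induced from a non-degenerate
character of the unipotent radical of $\mbf{B}(k)$. It is a projective
$\cO G$-module, unique up to isomorphism. Its character is
$\sum_{s\in\Sigma}\chi_s$, where $\chi_s$ is irreducible and lies in the series
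of $s$ (\cite[\S10]{DL}). We call the $\chi_s$ generic. Write $q^{n_s}c_s$, with
$c_s$ prime to $p$, for the order of the centralizer of the corresponding
semisimple element of the finite dual group. Here $n_s$ is half the number of
roots $\alpha$ with $s(\alpha^\vee)=1$. If $D$ is the Alvis--Curtis duality, then
\begin{equation}\label{eq:degree}
 \chi_s(1)=q^{n_s}|G|_{p'}/c_s,\qquad (D\chi_s)(1)=\pm|G|_{p'}/c_s
\end{equation}
by \cite[\S8.4]{Car}.

For good $\ell$, the next proposition is due to Li and Shotton \cite{LS}, after
work of Bonnaf\'e and Kessar \cite{BK}. See \cite{EteDL} for a geometric
approach. We give a proof that covers every $\ell\neq p$.

\begin{prop}\label{prop:End}
The subring $\End_G(\widetilde\Gamma)$ of $K^\Sigma$ is the image of $\cO[X]^W$.
\end{prop}
\begin{proof}
Write $\mc{E}$ for the first ring and $\mc{B}$ for the second. To prove
$\mc{B}\subset\mc{E}$, we show that $z_b=\sum_sb(s)\varepsilon_s$ lies in $\cO G$
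for $b\in\mb{Z}[X]^W$.

Let $t^{-1}u\in G$ be a Jordan decomposition. Let $\mbf{C}$ be the connected
centralizer of $t$. We take a maximally split maximal torus $\mbf{T}_1$ of
$\mbf{C}$, with cocharacter group $X_1$ and Weyl group $W_1$ in $\mbf{C}$. We view
$t$ as a coset of $X_1$ in $X_1\otimes\mb{Z}_{(p)}$, and $b$ as an invariant
function on $X_1$ with finite support. For $w\in W_1$, the map $wF-1$ identifies
$\mbf{T}_1^{wF}$ with $X_1/(wF-1)X_1$. So the coefficient of $t$ in the image of
$b$ in $\mb{Z}[\mbf{T}_1^{wF}]$ is
\[
 b_w=\sum_{\mu\in t}b(wF\mu-\mu).
\]
The regular character of $G$ is
$|G|_p^{-1}\sum_{\mbf{T}',\theta}\epsilon_{\mbf{G}}\epsilon_{\mbf{T}'}
R_{\mbf{T}'}(\theta)$ by \cite[7.5]{DL}. We multiply its component in each series
$s$ by $b(s)$ and apply the character formula \cite[4.2]{DL}. This shows that
the coefficient of $(t^{-1}u)^{-1}$ in $z_b$ is
\begin{equation}\label{eq:coeff}
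 \pm\frac1{|G|_p}\cdot\frac1{|W_1|}\sum_{w\in W_1}\sgn(w)\,b_w\,Q_w(u),
\end{equation}
where the $Q_w$ are the Green functions of $\mbf{C}$.

For each $F$-stable irreducible representation $E$ of $W_1$, choose an extension
to $W_1\rtimes\langle F\rangle$ in which $F$ has finite order. The functions
$w\mapsto\tr(wF,E)$ are orthonormal. Their $\ol{\mb{Z}}$-span $\mc{C}$ is stable
under complex conjugation and under multiplication by $\sgn$. Hence the average
of a product of two elements of $\mc{C}$ is an algebraic integer.

The function $w\mapsto Q_w(u)$ lies in $\mc{C}$, because it is the alternating
trace of the Frobenius twisted by $w$ on the cohomology of the Springer fiber
of $u$. This formula holds for all $p$ and $q$ (\cite{Lus}, \cite[\S5]{Sho}).
Next, choose a finite $W_1$-stable set $\Omega\subset t$ containing every $\mu$
that contributes to some $b_w$. Define an operator $\beta$ on $\mb{Z}[\Omega]$ by
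$\beta[\mu]=\sum_{\nu\in\Omega}b(F\mu-\nu)[\nu]$. Then $\beta w=F(w)\beta$ and
$b_w=\tr(w\beta)$. The eigenvalues of $\beta$ are algebraic integers, so the
isotypic decomposition shows that $w\mapsto b_w$ lies in $\mc{C}$. Thus
\eqref{eq:coeff} is integral at $\ell$.

It remains to compare discriminants. The ring $\mc{E}$ is a symmetric algebra
for the form $z\mapsto\sum_sz(s)\chi_s(1)/|G|$, since $\widetilde\Gamma$ is
projective. By \eqref{eq:degree}, its discriminant is $\prod_sc_s$ up to a unit.

By the assumption on the center, $\wh{T}/W$ is a product of an affine space and
a torus. The fixed point scheme of $F$ on it is finite over $\cO$, since it is
covered by the schemes $\wh{T}^{wF}$. It is therefore a flat local complete
intersection. Near $s\in\Sigma$, the generic fiber of $\wh{T}/W$ is formally the
quotient of the Lie algebra of $\wh{T}$ by the stabilizer of a point of $s$,
which is a reflection group. So the eigenvalues of $dF$ at $s$ are
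$\epsilon_iq^{d_i}$, where the $d_i$ are the degrees of this group and the
$\epsilon_i$ are the factors of the Frobenius twist. By the order formula for
finite reductive groups, the Jacobian $\det(1-dF)$ at $s$ is $c_s$ times a root
of unity. Hence the fixed point scheme is reduced and equal to $\Spec\mc{B}$.
Its discriminant is the norm of the Jacobian, which is again $\prod_sc_s$ up to
a unit. Therefore $\mc{B}=\mc{E}$.
\end{proof}

No point of $\Sigma_0$ has the same reduction as a point of
$\Sigma\setminus\Sigma_0$. So $\widetilde\Gamma$ has a direct summand $\Gamma$ with
character $\sum_{s\in\Sigma_0}\chi_s$, and $\End_G(\Gamma)=Z_0$.

The root hyperplanes cut $V(\mb{R})$ into faces. We write $A\leq B$ if $A$ lies
in the closure of $B$, and we denote the smallest face by $O$. Let $A\circ B$ be
the face containing $a+\epsilon b$ for $a\in A$, $b\in B$ and small
$\epsilon>0$. We use a face as a subscript in place of any of its points.

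A face $A$ determines a parabolic subgroup $P_A=L_AU_A$ of $G$, given by the
roots that are non-negative on $A$. Let $e_A\in\cO G$ be the averaging
idempotent of $U_A$, and let $R_A$ be the Harish-Chandra induction.
Harish-Chandra restriction preserves the series, and it sends the
Gelfand--Graev character to the Gelfand--Graev character by a theorem of Rodier
(\cite[Theorem 2.9]{DLM}). Projective modules are determined by their
characters. Hence $e_A\Gamma$ is the analogue of $\Gamma$ for $L_A$, and
$\End_{L_A}(e_A\Gamma)=Z_A$. The degenerate Gelfand--Graev modules are
\[
 \Gamma_A=R_A(e_A\Gamma)=\cO G\otimes_{\cO P_A}e_A\Gamma .
\]
The ring $Z_A$ acts on $\Gamma_A$, and $\Gamma_O=\Gamma$.

\begin{defn}
We put $\cS=\cS(G)=\End_G(\bigoplus_A\Gamma_A)$, where $A$ runs over the faces
of the fundamental chamber.
\end{defn}

For $A\leq B$, and for $w\in W^\phi$ with a representative $n\in G$, we have maps
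\begin{align*}
 \pi_{A,B}&\colon\Gamma_B\to\Gamma_A, & g\otimes x&\mapsto g\otimes x,\\
 \iota_{B,A}&\colon\Gamma_A\to\Gamma_B, &
 g\otimes x&\mapsto\textstyle\sum_{l\in P_A/P_B}gl\otimes e_Bl^{-1}x,\\
 \kappa_w&\colon\Gamma_A\to\Gamma_{wA}, & g\otimes x&\mapsto gn^{-1}\otimes nx.
\end{align*}
Each of the three families is compatible with composition. The isomorphism
$\kappa_w$ is the identity if $w\in W_A^\phi$. Every face is conjugate to a face
of the fundamental chamber. So a right $\cS$-module $N$ is the same as a
contravariant $\cO$-linear functor $\Gamma_A\mapsto N_A$ on the full subcategory
formed by all the $\Gamma_A$. We write $f^*$ for the action of a morphism $f$.
An $\cO G$-module $M$ gives the $\cS$-module $M_A=\Hom_G(\Gamma_A,M)$. All
modules are assumed to be finitely generated.

By the two adjunctions between Harish-Chandra induction and restriction,
\begin{equation}\label{eq:rankone}
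 \Hom_G(\Gamma_A,\Gamma)=\pi_{O,A}Z_A,\qquad
 \Hom_G(\Gamma,\Gamma_A)=Z_A\iota_{A,O},
\end{equation}
and both are free of rank one over $Z_A$.

We say that $f\colon\Gamma_B\to\Gamma_A$ is supported on a union $\mc{D}$ of
$(P_B,P_A)$-double cosets if
$f(1\otimes e_B\Gamma)\subset\cO\mc{D}\otimes e_A\Gamma$. We call $f$
\emph{elementary} if it is supported on $P_BP_A$. The term of the trivial double
coset in the Mackey formula says the following. The elementary maps are the
composites $f_h\,\iota_{B\circ A,B}$, where
\begin{equation}\label{eq:mackey}
 f_h\colon\Gamma_{B\circ A}\to\Gamma_A,\qquad
 g\otimes x\mapsto ge_{B\circ A}\otimes h(x),
\end{equation}
and $h\in\Hom_{L_{A\circ B}}(e_{B\circ A}\Gamma,e_{A\circ B}\Gamma)$ is uniquely
determined.

\begin{lem}\label{lem:pi}
Assume $\Phi_B\subset\Phi_A$. There is a unique elementary map
$\pi_{A,B}\colon\Gamma_B\to\Gamma_A$ with $\pi_{O,A}\pi_{A,B}=\pi_{O,B}$. It is
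linear with respect to $Z_A\to Z_B$, and the elementary maps
$\Gamma_B\to\Gamma_A$ form the module $\pi_{A,B}Z_B$. If $\Phi_B=\Phi_A$, then
$\pi_{A,B}$ is an isomorphism.
\end{lem}
\begin{proof}
We have $B\circ A=B$ and $\Phi_{A\circ B}=\Phi_B$. The map
\[
 \Theta\colon R_B(e_B\Gamma)\to R_{A\circ B}(e_B\Gamma),\qquad
 g\otimes x\mapsto ge_B\otimes x,
\]
is an isomorphism by the theorem of Dipper--Du \cite{DD} and Howlett--Lehrer
\cite{HL} on independence of the parabolic subgroup. By \eqref{eq:mackey}, the
elementary maps are
\[
 f_h=\pi_{A,A\circ B}\,R_{A\circ B}(h)\,\Theta .
\]
They are $Z_A$-linear, because each factor respects the series. By adjunction,
\[
 h\longmapsto\pi_{O,A}f_h=\pi_{O,A\circ B}\,R_{A\circ B}(h)\,\Theta
\]
is a $Z_B$-linear bijection onto $\Hom_G(\Gamma_B,\Gamma)$. By
\eqref{eq:rankone}, the preimage of $\pi_{O,B}$ generates
$\Hom_{L_B}(e_B\Gamma,e_{A\circ B}\Gamma)$. The two modules are isomorphic, so
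this generator is an isomorphism. If $\Phi_B=\Phi_A$, then $A\circ B=A$, and the
last claim follows.
\end{proof}

For $A\leq B$ this is the map $\pi_{A,B}$ defined before. By uniqueness, the maps
$\pi_{A,B}$ are compatible with the $\kappa_w$.

\begin{lem}\label{lem:gen}
Every map $\Gamma_B\to\Gamma_A$ is a sum of maps
$\kappa_w^{-1}\pi_{wA,C}\,z\,\iota_{C,B}$, where $C=B\circ wA$, $z\in Z_C$, and
$w$ runs over representatives of $W_B^\phi\backslash W^\phi/W_A^\phi$.
\end{lem}
\begin{proof}
A map supported on $P_BwP_A$ is an elementary map $\Gamma_B\to\Gamma_{wA}$
followed by $\kappa_w^{-1}$. The map $f_h$ in \eqref{eq:mackey} is itself
elementary, so Lemma \ref{lem:pi} applies to it.
\end{proof}

For projective $\cO G$-modules $Q$ and $Q'$, the form $|G|^{-1}\tr(ff')$ is a
perfect pairing between $\Hom_G(Q',Q)$ and $\Hom_G(Q,Q')$. By
\eqref{eq:rankone},
\[
 \tau_A(z)=|G|^{-1}\tr(\pi_{O,A}\,z\,\iota_{A,O})
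\]
is therefore a symmetrizing form on $Z_A$. For $A\leq B$ and $z\in Z_B$, the map
$\pi_{A,B}\,z\,\iota_{B,A}$ is induced from an endomorphism of $e_A\Gamma$. So it is
an element $t_{A,B}(z)$ of $Z_A$, and
\begin{equation}\label{eq:tau}
 \tau_A\circ t_{A,B}=\tau_B .
\end{equation}

\section{Categorical equivalence}

For faces $C$ and $D$, let $(C,D)$ be the cell $C+iD\subset V(\mb{C})$. On this
cell we have $\Phi_v=\Phi_{C\circ D}$. A sheaf that is constant on the cells is
the same as a functor on the ordered set of cells.

\begin{lem}\label{lem:sheaf}
Let $N$ be an $\cS$-module. There is a constructible $\cZ$-module $\cW(N)$ with
stalk $N_{C\circ D}$ on $(C,D)$, with generization map
$\pi_{C\circ D,\,C'\circ D'}^*$ for $(C,D)\leq(C',D')$, and with equivariant
structure given by the $\kappa_w$. Moreover $\cW(\Gamma)=\cZ$.
\end{lem}
\begin{proof}
Let $(C,D)\leq(C',D')\leq(C'',D'')$, and let $A$, $A'$, $A''$ be the three
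associated faces. We have $P_{A'}=U_{C'}(P_{A'}\cap L_{C'})$ and
$U_{C'}\subset U_{C''}\subset P_{A''}$. A root that is zero on $C'$ and
non-negative on $D'$ is zero on $C$ and non-negative on $D$. Hence
$P_{A'}\cap L_{C'}\subset P_A$, and
\[
 P_{A''}P_{A'}P_A=P_{A''}P_A .
\]
So $\pi_{A,A'}\pi_{A',A''}$ is elementary, and it equals $\pi_{A,A''}$ by Lemma
\ref{lem:pi}. We thus obtain a sheaf. The same lemma shows that it is a
$\cZ$-module and is locally constant on the strata. It descends to $Y(\mb{C})$,
since $\kappa_w=1$ on $\Gamma_A$ for $w\in W_A^\phi$. The generators $\pi_{O,A}$
form an invariant section of $\cW(\Gamma)$, and this gives the last claim by
\eqref{eq:rankone}.
\end{proof}

These sheaves are described locally by Levi subgroups. For a face $A$, let
$V_A$ be the union of the cells $(C,D)$ with $C\geq A$. Then $V_A/W_A^\phi$ is an
open neighborhood of the image of $A$ in $Y(\mb{C})$. The faces $B\geq A$
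correspond bijectively to the faces for $\mbf{L}_A$, and $\Gamma_B$ is obtained by
applying $R_A$ to the corresponding module for $L_A$. So an $\cS(G)$-module $N$
restricts to an $\cS(L_A)$-module $N^A$. The functor $R_A$ carries the maps
$\iota$ and $\kappa_w$ for $L_A$ to those for $G$. It does the same for the maps
$\pi$, by the uniqueness in Lemma \ref{lem:pi}. Therefore
\begin{equation}\label{eq:local}
 \cW(N)|_{V_A}=\cW(N^A)|_{V_A}
\end{equation}
as $W_A^\phi$-equivariant $\cZ$-modules. Over $V_A$, the cuspidal pairs for $G$
and for $L_A$ are the same.

\begin{prop}\label{prop:char0}
For every $\cS_K$-module $N$, the sheaf $\cW(N)$ satisfies conditions (1) and (2)
of Definition \ref{defn:Sh}. The functor $\cW$ is an equivalence from
$\cS_K$-modules to the constructible $\cZ_K$-modules satisfying these two
conditions.
\end{prop}
\begin{proof}
The algebra $\cS_K$ is semisimple. Its simple modules come from the irreducible
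representations $\chi$ of $G$ that occur in some $1_s\Gamma_{A,K}=R_A\chi_s$. A
Harish-Chandra restriction of $\chi_s$ is the sum of the $\chi_{s'}$ with $s'$
above $s$. So $\chi_s$ is cuspidal if and only if the pair $(A,s)$ is, and the
$\chi$ in question are those with generic cuspidal support. Their
Harish-Chandra series correspond to the components of $Y^\circ$. If $\chi$ lies
in the series of $(A,s)$ and $S$ is the stratum containing $A$, then
$\cW(\chi)^\circ$ is supported on $S/W(S,s)$, with stalk
$\Hom_G(R_A\chi_s,\chi)$.

We call the real faces contained in $S$ its chambers. For chambers $A$ and $B$,
let $\gamma(B,A)$ be the class of paths from $B$ to $A$ whose interior points
have imaginary part in $B$. The chain of cells
\[
 (B,O)\leq(B,B)\geq(O,B)\leq(A,B)\geq(A,O)
\]
shows that the transport along $\gamma(B,A)$ is $\pi_{B,A}^*$.

We first prove (2). By \eqref{eq:local}, applied to an open face of a wall $H$,
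we may assume that $\mbf{L}_A$ is a maximal proper Levi subgroup. Then $T_H$ is
given by an endomorphism of $R_A\chi_s$. It acts by $1$ on the generic
constituent $\chi$, because $\cW(\Gamma)^\circ=\cZ^\circ$ is constant. If $W(S,s)$
is trivial, then $R_A\chi_s=\chi$, and $T_H=1$. Otherwise
$R_A\chi_s=\chi\oplus\chi'$ with $\chi'$ irreducible and different from $\chi$.
In this case $\chi$ has a non-zero Harish-Chandra restriction to just one proper
standard parabolic subgroup, and this restriction is conjugate to $\chi_s$.
Hence $\chi'=\pm D\chi$, and $\chi(1)/\chi'(1)=q^{n(H,s)}$ by \eqref{eq:degree}.
The endomorphism $T_H$ is supported on the double coset of the reflection, so
its trace on $R_A\chi_s$ is zero. Therefore it acts on $\chi'$ by $-q^{n(H,s)}$.

We return to the general case. Let $\mc{H}$ be the quotient of the group algebra
of $\pi_1(S/W(S,s))$ by the relations in (2). We claim that the paths
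$\gamma(A,wA)$ with $w\in W(S,s)$ span $\mc{H}$. By \cite{Sal}, the fundamental
groupoid of $S$ is generated by the paths $\gamma(B,B')$ between adjacent
chambers, which we call crossings. The composite of the crossings along a
minimal gallery from $B$ to $B''$ is $\gamma(B,B'')$. Crossing a wall $H$ and
crossing back gives a positive loop around $H$ in $S$. Modulo the relations,
this loop is either $1$ or $T_H^2$. In the second case $T_H$ is the image of a
single crossing, and $T_H^2$ is a combination of $1$ and $T_H$. It follows first
that inverses of crossings are combinations of galleries. Further, a
non-minimal gallery is homotopic to one of the same length that crosses some
wall twice in succession, so it is a combination of shorter galleries. This
proves the claim.

The monodromy maps $\mc{H}$ to $\End_G(R_A\chi_s)^{\mathrm{op}}$, which has
dimension $|W(S,s)|$ by the Mackey formula. The paths $\gamma(A,wA)$ go to
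non-zero elements supported on distinct double cosets. So this map is an
isomorphism. Thus $N\mapsto\cW(N)^\circ$ is an equivalence from $\cS_K$-modules
to the local systems on $Y^\circ$ satisfying (2).

Next we prove (1). By \eqref{eq:local}, it suffices to consider the stalk at $0$
of $\cW(\chi)$ for an irreducible $\chi$. By dilation, the stalk at $0$ of
$j_*\cW(\chi)^\circ$ is $H^0(Y^\circ,\cW(\chi)^\circ)$. If $\chi$ is generic, then
$\cW(\chi)$ is a summand of $\cZ_K$. Both stalks are then lines, and the map
between them is non-zero. Now assume that $\chi$ is not generic. The constant
local system on its component belongs to the generic member of its
Harish-Chandra series. So $\cW(\chi)^\circ$ is irreducible and non-constant, and
both stalks are zero.

The last assertion of the proposition now follows from \eqref{eq:adj}.
\end{proof}

The sheaf $\cW(N)$ records the maps $\pi$, the maps $\kappa_w$ and the actions of
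the rings $Z_A$. The next lemma recovers the maps $\iota$.

\begin{lem}\label{lem:ext}
Let $N$ be an $\cS_K$-module and $A$ a face. Every $Z_A$-linear map
$\lambda_A\colon N_A\to Z_{A,K}$ extends to a unique germ of a morphism
$\lambda\colon\cW(N)\to\cZ_K$ at the image in $Y(\mb{C})$ of a point of $A$. For
$B\geq A$, its component $\lambda_B\colon N_B\to Z_{B,K}$ satisfies
\begin{equation}\label{eq:key}
 \tau_B\circ\lambda_B=\tau_A\circ\lambda_A\circ\iota_{B,A}^* .
\end{equation}
\end{lem}
\begin{proof}
By \eqref{eq:local} and dilation, such germs are the same as global morphisms
$\cW(N^A)\to\cW(e_A\Gamma_K)$ for the group $L_A$. By Proposition
\ref{prop:char0}, these are the maps of $\cS(L_A)_K$-modules from $N^A$ to the
module given by $e_A\Gamma_K=\bigoplus_{s\in\Sigma_A}\chi_s$. The multiplicity
space of $\chi_s$ in $N^A$ is $1_sN_A$. Hence $\lambda\mapsto\lambda_A$ is
bijective. Being a map of modules, $\lambda$ commutes with $\iota_{B,A}^*$, which
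acts on the target by $t_{A,B}$. So
$t_{A,B}\circ\lambda_B=\lambda_A\circ\iota_{B,A}^*$, and \eqref{eq:key} follows
from \eqref{eq:tau}.
\end{proof}

\begin{thm}\label{thm:equiv}
The functor $\cW$ is an equivalence
\[
 \Lat(\cS(G))\cong\Sh_q(Y,\cZ).
\]
For each face $A$, it identifies the functor $N\mapsto N_A$, together with its
action of $Z_A$, with the stalk at a point of $A$.
\end{thm}
\begin{proof}
On either side, an object is a lattice in an object over $K$, and a morphism is
a morphism over $K$ that preserves the lattices. Let $N$ be an $\cS_K$-module.
By Proposition \ref{prop:char0}, it suffices to match the $\cS$-lattices in $N$
with the constructible $\cZ$-lattices $\cF\subset\cW(N)$ that satisfy (3).

Let $\cF$ be a constructible $\cZ$-lattice, and let $\cF_A\subset N_A$ be its
stalk on the real cell $(A,O)$. The cells
\[
 (C,D)\leq(C\circ D,D)\geq(C\circ D,O)
\]
lie in one stratum, and the generization maps between them are identities. So
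the stalk of $\cF$ on $(C,D)$ is $\cF_{C\circ D}$. For $\Phi_B\subset\Phi_A$, the
generization map for $(O,A)\leq(B,A)$ is $\pi_{A,B}^*$. Thus $\cF$ is the same as
a family of lattices $\cF_A$ that is stable under the rings $Z_A$ and under all
the maps $\pi^*$ and $\kappa_w^*$. By Lemma \ref{lem:gen}, this family is an
$\cS$-lattice if and only if
\begin{equation}\label{eq:stable}
 \iota_{B,A}^*\cF_B\subset\cF_A\qquad\text{for all }A\leq B .
\end{equation}

By Lemma \ref{lem:ext}, condition (3) at a point of $A$ says that
$\lambda_B(\cF_B)\subset Z_B$ for all $B\geq A$ and all
$\lambda_A\in\Hom_{Z_A}(\cF_A,Z_A)$. Since $\tau_B$ is symmetrizing and $\lambda_B$
is $Z_B$-linear, this inclusion is equivalent to
$\tau_B\lambda_B(\cF_B)\subset\cO$. Since $\tau_A$ is symmetrizing,
$\tau_A\lambda_A$ runs over all of $\Hom_\cO(\cF_A,\cO)$. By \eqref{eq:key},
condition (3) therefore says that every element of $\Hom_\cO(\cF_A,\cO)$ is
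integral on $\iota_{B,A}^*\cF_B$. This is \eqref{eq:stable}.
\end{proof}

\section{Change of the finite field}

Let $\mbf{G}'$ be a connected reductive group over a field with $q'$ elements,
where $q'$ is prime to $m\ell$. We assume that it has the same based root datum
$\Psi$ as $\mbf{G}$, and we write $q'\phi'$ for its Frobenius. The ring $\cO$ is
taken large enough for both groups.

\begin{thm}\label{thm:change}
Assume that $(q,\phi)$ and $(q',\phi')$ generate the same closed subgroup of
$(\mb{Z}/m\times\mb{Z}_\ell)^\times\times\Aut(\Psi)$. Then there is an isomorphism
of $\cO$-algebras
\[
 \cS(G)\cong\cS(G')
\]
that matches the idempotents of the summands $\Gamma_A$ and is the identity on
the rings $Z_A$. It induces a bijection between the irreducible characters with
generic cuspidal support in the blocks considered, and a bijection between the
simple modules with a degenerate Whittaker model. These bijections preserve
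the decomposition numbers and the inertial parameters.
\end{thm}
\begin{proof}
The two pairs generate the same procyclic group, so $(q',\phi')=(q,\phi)^a$ for
some $a\in\wh{\mb{Z}}^\times$. Hence $V$, $W^\phi$ and the sets $\Sigma_v$ are the
same for the two groups. So are $Y$, $\cZ$, $Y^\circ$ and the integers $n(H,s)$.
The categories $\Sh_q(Y,\cZ)$ and $\Sh_{q'}(Y,\cZ)$ differ only in condition (2).

On a complex variety, algebraically constructible sheaves of $\cO$-modules for
the classical topology are equivalent to constructible \'etale $\cO$-sheaves.
The equivalence respects inverse images, direct images, tensor products and
internal Hom (\cite[6.1.2]{BBD}). The varieties $Y$ and $Y^\circ$, the map $j$,
the strata and their walls are defined over $\mb{Q}$. So an automorphism $\sigma$
of $\mb{C}$ gives an $\cO$-linear autoequivalence $\sigma^*$ of our category of
constructible sheaves. It commutes with the above operations and with the
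stalks at points of $V(\mb{Q})$.

On $V$, the sheaf $\cZ$ is pulled back from the finite ordered set of strata.
So it has a canonical $W^\phi$-equivariant model over $\mb{Q}$. This gives an
isomorphism $\sigma^*\cZ\cong\cZ$ that is the identity on the stalks at rational
points. Hence $\sigma^*$ acts on the constructible $\cZ$-modules, and it
preserves conditions (1) and (3).

The inertia group of a wall is $\wh{\mb{Z}}(1)$, on which $\sigma$ acts by the
cyclotomic character. This character is surjective onto $\wh{\mb{Z}}^\times$. So
we can choose $\sigma$ such that, for all $\cF$ and $H$, the local monodromy of
$(\sigma^*\cF)^\circ$ at $H$ is conjugate to the $a$-th power of that of
$\cF^\circ$. Suppose that $T_H$ is semisimple with eigenvalues in $\{1,-q^n\}$.
Then $T_H^a$ is semisimple with eigenvalues in $\{1,-q'^n\}$, because
$(-1)^a=-1$. Applying the same argument to $\sigma^{-1}$, we obtain an equivalence
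\[
 \sigma^*\colon\Sh_q(Y,\cZ)\cong\Sh_{q'}(Y,\cZ).
\]

Every face contains a rational point. By Theorem \ref{thm:equiv}, we get an
equivalence $\Lat(\cS(G))\cong\Lat(\cS(G'))$ that commutes with the functors
$N\mapsto N_A$ and with the actions of the rings $Z_A$. The Yoneda lemma gives
the isomorphism of algebras. Finally, the decomposition matrix of $\cS(G)$
consists of the non-zero rows of those columns of the decomposition matrix of
$G$ that belong to the indecomposable summands of the $\Gamma_A$.
\end{proof}

From now on the groups are split and $m=1$.

\begin{lem}\label{lem:typeA}
Assume that, for some face $A$, the index $[G:P_A]$ is prime to $\ell$ and all
components of $\Phi_A$ are of type $\mathrm{A}$. Then every indecomposable
projective module in the principal block of $\cO G$ is a summand of some
$\Gamma_B$.
\end{lem}
\begin{proof}
Let $U$ be the unipotent radical of a Borel subgroup of $L_A$. We claim that
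every non-zero representation of $L_A$ over the residue field of $\cO$ has an
eigenvector for $U$. For $\GL_n$ this is the usual argument with derivatives.
One restricts to the mirabolic subgroup and takes a non-zero eigenspace of its
unipotent radical, for the trivial or the standard character. This is a module
for the next smaller mirabolic subgroup, and one repeats. The case of $\SL_n$
follows by inducing to $\GL_n$. The general case follows by pulling back to the
simply connected cover of the derived group, and treating one factor at a time.

The module induced from a linear character of $U$ is a degenerate
Gelfand--Graev module. So every indecomposable projective $\cO L_A$-module is a
summand of such a module.

The bimodule $\cO Ge_A\otimes_{\cO L_A}e_A\cO G$ is the permutation module of
$G\times G$ on the cosets of $\{(x,y)\in P_A^2\mid xU_A=yU_A\}$. This subgroup
and the diagonal subgroup have a common Sylow $\ell$-subgroup. The Scott summand
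of a transitive permutation module, that is, the indecomposable summand with a
trivial quotient, depends only on a Sylow $\ell$-subgroup of the stabilizer
(\cite{Bro}). For the diagonal subgroup it is the principal block. So a
projective module $Q$ in the principal block is a summand of $R_A(e_AQ)$, and the
lemma follows.
\end{proof}

\begin{cor}\label{cor:principal}
Assume that $q$ and $q'$ generate the same closed subgroup of
$\mb{Z}_\ell^\times$, and that $G$ satisfies the assumption of Lemma
\ref{lem:typeA}. Then the principal blocks of $\cO G$ and $\cO G'$ are Morita
equivalent. This applies if $\ell$ is odd and good, and $q-1$ and $q'-1$ have
the same positive $\ell$-adic valuation.
\end{cor}
\begin{proof}
For every $d$, the numbers $q^d-1$ and $q'^d-1$ have the same valuation. So $G'$
also satisfies the assumption of Lemma \ref{lem:typeA}. Each principal block is
therefore Morita equivalent to the block of $\cS$ containing the trivial
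character. That character corresponds to the local system of rank one on the
component of the open stratum with $s=1$ for which all $T_H$ equal $-q$. The
$T_H$ generate the braid group, so Theorem \ref{thm:change} matches the two
trivial characters. This proves the first claim.

In the situation of the second claim, $q$ and $q'$ generate the same subgroup
$1+\ell^n\mb{Z}_\ell$, and $[G:P_A]\equiv[W:W_A]$ modulo $\ell$. We choose $\Phi_A$
in each component of $\Phi$. We take the whole component in type $\mathrm{A}$,
and type $\mathrm{A}_{r-1}$ in types $\mathrm{B}_r$, $\mathrm{C}_r$ and
$\mathrm{D}_r$. We take type $\mathrm{A}_4$ in $\mathrm{E}_6$, type $\mathrm{A}_6$
in $\mathrm{E}_7$ and $\mathrm{E}_8$, and the empty set in $\mathrm{G}_2$ and
$\mathrm{F}_4$. In each case only bad primes divide $[W:W_A]$.
\end{proof}

We label the unipotent principal series characters $\rho_E$ by the irreducible
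representations $E$ of $W$, so that $\rho_1$ is the Steinberg character. Under
the assumption of Lemma \ref{lem:typeA}, every unipotent character of the
principal block has generic cuspidal support, so it is one of these. For
classical groups, compare the next result with \cite{DJ} and \cite{GH}.

\begin{prop}\label{prop:young}
Assume that $\ell$ divides $q-1$. Consider the vectors
$(\langle Q,\rho_E\rangle)_E$, where $Q$ is an indecomposable summand of some
$\Gamma_A$. The non-zero ones are exactly the vectors $(\langle M,E\rangle)_E$,
where $M$ is an indecomposable summand of some $\cO[W/W_A]$.
\end{prop}
\begin{proof}
We index the faces of the fundamental chamber $C_0$ by sets $I$ of simple roots.
Put $\Lambda=\cO[[x^{1/2}-1]]$. Let $H(x)$ be the Hecke algebra of $W$ over
$\Lambda$, with relations $(T_\alpha-1)(T_\alpha+x)=0$. Let $M_I$ be the module
induced from the character $T_\alpha\mapsto1$ of the parabolic subalgebra of $I$,
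and put $S(x)=\End(\bigoplus_IM_I)$. For an $H(x)$-module $E$, the space
$\Hom(M_I,E)$ is the space $E^I$ of vectors fixed by the $T_\alpha$ with
$\alpha\in I$. The algebra $S(x)$ is free over $\Lambda$, with a basis indexed by
the minimal representatives $w$ of the double cosets $W_J\backslash W/W_I$ (see
\cite{DPS}). Up to a power of $x$, the basis element of $w$ acts by
\[
 E^I\xrightarrow{\ T_w\ }E^{J'}\xrightarrow{\ \sum_dx^{-l(d)}T_d\ }E^J .
\]
Here $J'=J\cap wI$, and $d$ runs over the minimal representatives of
$W_J/W_{J'}$.

Now specialize at $x=q$. By Proposition \ref{prop:char0}, the stalk of
$\cW(\rho_E)$ at the face $I$ is $E^I$. We compare the above operators with those
of Lemma \ref{lem:gen}, for faces $A$, $B$, $C$ of types $I$, $J$, $J'$. The maps
$\pi_{wA,C}\pi_{C,C_0}$ and $\pi_{wA,wC_0}\pi_{wC_0,C_0}$ are elementary, hence
equal. So $(\kappa_w^{-1}\pi_{wA,C})^*$ is the restriction of $T_w$. By
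\eqref{eq:local}, the map $\iota_{C,B}^*$ is a multiple of the projection onto
$E^J$. The multiple is the scalar by which $\sum_{l\in P_B/P_C}le_Cl^{-1}$ acts on
the Steinberg representation of $L_B$. Taking traces, we find that it is
$\sum_dq^{-l(d)}$. The ring $Z_C$ acts through $\cO$. Therefore the image of
$\cS$ in its action on the $\rho_E$ is $S(q)$.

Since $\Lambda$ is complete and local, the primitive idempotents of $S(x)$ give
those of $S(q)$ and of $S(1)=\End_W(\bigoplus_I\cO[W/W_I])$, up to conjugacy. By
Tits's deformation theorem, the irreducible characters of $S(x)$ specialize to
those of $S(q)$ and of $S(1)$. Their values on an idempotent are integers, so
they are unchanged by specialization. These values are the two multiplicities.
\end{proof}

\begin{rem}
If all components of $\Phi$ are of type $\mathrm{A}$, the proof of Lemma
\ref{lem:typeA} shows, for any $m$, that the $\Gamma_A$ generate the blocks
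considered. Theorem \ref{thm:equiv} then describes all $\cO G$-lattices. In the
other types, we do not know whether the isomorphism of Theorem
\ref{thm:change} always extends to a Morita equivalence of the blocks.
\end{rem}

\begin{thebibliography}{DLM92}

\bibitem[BBD82]{BBD}
A.~Beilinson, J.~Bernstein and P.~Deligne, Faisceaux pervers,
Ast\'erisque 100 (1982).

\bibitem[BK08]{BK}
C.~Bonnaf\'e and R.~Kessar, On the endomorphism algebras of modular
Gelfand--Graev representations, J. Algebra 320 (2008).

\bibitem[BMO12]{BMO}
C.~Broto, J.~M{\o}ller and B.~Oliver, Equivalences between fusion systems of
finite groups of Lie type, J. Amer. Math. Soc. 25 (2012).

\bibitem[Bro85]{Bro}
M.~Brou\'e, On Scott modules and $p$-permutation modules: an approach through
the Brauer morphism, Proc. Amer. Math. Soc. 93 (1985).

\bibitem[Car85]{Car}
R.~W.~Carter, Finite groups of Lie type: conjugacy classes and complex
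characters, Wiley, 1985.

\bibitem[CR08]{CR}
J.~Chuang and R.~Rouquier, Derived equivalences for symmetric groups and
$\mathfrak{sl}_2$-categorification, Ann. of Math. 167 (2008).

\bibitem[DL76]{DL}
P.~Deligne and G.~Lusztig, Representations of reductive groups over finite
fields, Ann. of Math. 103 (1976).

\bibitem[DLM92]{DLM}
F.~Digne, G.~Lehrer and J.~Michel, The characters of the group of rational
points of a reductive group with non-connected centre, J. Reine Angew. Math.
425 (1992).

\bibitem[DD93]{DD}
R.~Dipper and J.~Du, Harish-Chandra vertices, J. Reine Angew. Math. 437 (1993).

\bibitem[DJ89]{DJ}
R.~Dipper and G.~James, The $q$-Schur algebra, Proc. London Math. Soc. 59
(1989).

\bibitem[DPS98]{DPS}
J.~Du, B.~Parshall and L.~Scott, Stratifying endomorphism algebras associated
to Hecke algebras, J. Algebra 203 (1998).

\bibitem[Ete25]{EteDL}
A.~Eteve, Jordan decomposition, categorical traces and Deligne--Lusztig theory,
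arXiv:2501.04113.

\bibitem[Ete26]{EteGen}
A.~Eteve, Generic unipotent representations of finite reductive groups,
arXiv:2611.16014.

\bibitem[GH97]{GH}
J.~Gruber and G.~Hiss, Decomposition numbers of finite classical groups for
linear primes, J. Reine Angew. Math. 485 (1997).

\bibitem[HL94]{HL}
R.~Howlett and G.~Lehrer, On Harish-Chandra induction and restriction for
modules of Levi subgroups, J. Algebra 165 (1994).

\bibitem[Iha91]{Iha}
Y.~Ihara, Braids, Galois groups, and some arithmetic functions, Proceedings of
the ICM (Kyoto, 1990).

\bibitem[Ima25]{Ima}
N.~Imai, Finite Langlands correspondence, arXiv preprint, 2025.

\bibitem[IV25]{IV}
N.~Imai and D.~A.~Vogan, Jr., Langlands parameters for reductive groups over
finite fields, arXiv:2506.06961.

\bibitem[KS20]{KS}
M.~Kapranov and V.~Schechtman, Parabolic induction and perverse sheaves on
$W\backslash\mathfrak{h}$, arXiv preprint, 2020.

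\bibitem[LS23]{LS}
T.-J.~Li and J.~Shotton, On endomorphism algebras of Gelfand--Graev
representations II, Bull. London Math. Soc. 55 (2023).

\bibitem[Lus90]{Lus}
G.~Lusztig, Green functions and character sheaves, Ann. of Math. 131 (1990).

\bibitem[Ope26]{Don}
OpenAI, Integral Donovan finiteness over Witt vectors, preprint, 2026,
github.com/openai/math.

\bibitem[Pui90]{Pui}
L.~Puig, Alg\`ebres de source de certains blocs des groupes de Chevalley,
Ast\'erisque 181--182 (1990).

\bibitem[Rou22]{Rou}
R.~Rouquier, Modular representations of finite groups and Lie theory,
arXiv:2202.08451.

\bibitem[Sal87]{Sal}
M.~Salvetti, Topology of the complement of real hyperplanes in $\mb{C}^N$,
Invent. Math. 88 (1987).

\bibitem[Sha81]{Sha}
F.~Shahidi, On certain $L$-functions, Amer. J. Math. 103 (1981).

\bibitem[Sho95]{Sho}
T.~Shoji, Character sheaves and almost characters of reductive groups, II,
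Adv. Math. 111 (1995).

\end{thebibliography}

\end{document}
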